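# Non-birational Verra fourfolds with equivalent Kuznetsov components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Kuznetsov component of a Verra fourfold does not determine its birational type, answering a question of Jacovskis and Meinsma. For every $n$, we find $n$ pairwise non-birational smooth Verra fourfolds with equivalent Kuznetsov components. Using Gromov–Witten invariants of one-parameter families, we turn a birational map into a chain of rational curves on a modular surface. We then exclude this chain with the geometric Frey–Mazur theorem of Bakker and Tsimerman.

## 1. Introduction

A *birational categorical Torelli theorem* recovers the birational type of a variety from a component of its derived category. The best-known conjecture of this kind is due to Huybrechts and concerns cubic fourfolds. We study its analogue for *Verra fourfolds*, the smooth double covers $V\to\mathbf P^2\times\mathbf P^2$ with branch divisor of bidegree $(2,2)$.

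The first projection makes $V$ a quadric surface bundle. If the discriminant sextic is smooth, the bundle defines a K3 surface $S$ of degree two and a class $\alpha\in\operatorname{Br}(S)[2]$. The Kuznetsov component is then
$$\mathcal A_V\simeq \mathrm D^b(S,\alpha).$$
Jacovskis and Meinsma prove that $\mathcal A_V$ determines a very general $V$. They ask whether arbitrary Verra fourfolds with equivalent Kuznetsov components are birational [JM, §7.1]. The answer is no.

**Theorem A** (= Corollary 8.2). *For every $n$, there exist $n$ Verra fourfolds with Fourier–Mukai equivalent Kuznetsov components, no two of which are birational.*

The examples vary in families of dimension 18. Let $m=p_1\cdots p_r$ be a product of distinct odd primes, and set
$$T=\langle-2\rangle\oplus\langle 2m^2\rangle\oplus U(2)\oplus E_8(-1)^{\oplus2}.$$
For $m$ large, a very general period $\omega$ of $T$ belongs to a Verra fourfold $V(\omega)$. For $u\in\{\pm1\}^r$, Section 3 provides an isometry $g_u$ of $T$ acting by $u_i$ on the $p_i$-part of the discriminant group.

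**Theorem B** (= Theorem 8.1). *There is an integer $d_0$ with the following property. If every $p_i\equiv-1\pmod{d_0}$ and $\omega$ is very general, then the fourfolds $V(g_u\omega)$ have equivalent Kuznetsov components, and*
$$V(g_u\omega)\text{ is birational to }V(g_v\omega)\implies u=\pm v.$$

### Sketch of the proof

These fourfolds have isometric transcendental lattices and the same Gromov–Witten invariants. To separate them, we spread out a hypothetical birational map and restrict it to a complete curve $B$ in the moduli space. This gives a birational map of fivefolds over $B$.

We choose $B$ so that each fivefold is related by blow-ups to a K3-fibred threefold. A derivative of the Gromov–Witten potential of this threefold is a modular form, and its germ determines a point of a Shimura variety (Theorem 4.1). By Iritani's blow-up formula, every fivefold in a weak factorisation acquires such a *Kähler point*, with coordinates in its ring of quantum parameters (Theorem 5.3).

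After restricting the parameters, the Kähler point lies on a modular surface (Theorem 6.1). Each of the two Verra families singles out a curve on this surface. Taking initial terms with respect to ample classes gives
$$\text{a birational map}\implies\text{a chain of rational curves joining the two curves}.$$
A quadratic character is constant along such chains (Theorem 7.2), and it distinguishes the two curves.

### Relation to previous work

Jacovskis, Meinsma and Moschetti constructed Verra fourfolds with arbitrarily many non-isomorphic Fourier–Mukai partners [JMM].

Following a summand of quantum cohomology through a weak factorisation is the method of atoms of Katzarkov, Kontsevich, Pantev and Yu [KKPY]. It was applied to Verra fourfolds in [BGMP, Fay, Gué]. Its compatibility with integral transcendental lattices is due to OpenAI [OAI] and Guéré [Gué], whose argument we follow in Lemma 3.2. These lattices agree in our examples, so a further invariant is needed.

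The automorphic nature of the potential of a K3 fibration goes back to heterotic duality, in particular to Harvey and Moore [HM]. We use it through [MP, KMPS, Bor].

### Notation and conventions

We work over $\mathbf C$. Centres of blow-ups are smooth and connected. For a surface or fourfold $X$, we write $T(X)$ for the transcendental lattice in the middle cohomology modulo torsion.

## 2. Background

### 2.1. Lattices

Let $L$ be an even lattice, with discriminant group $A_L=L^*/L$. If $L$ is indefinite and $A_L$ needs at most $\operatorname{rk}L-2$ generators, then $L$ is determined by its signature and discriminant form, and $O(L)\to O(A_L)$ is surjective [Nik, Theorem 1.14.2].

If $L$ has signature $(2,n)$, we write $D(L)$ for a component of its period domain and $O^+(L)$ for the stabiliser of this component.

### 2.2. Quantum connections

Let $X$ be smooth and projective, and let $A(X)$ be the complex span of its Hodge classes. Choose a homogeneous basis, with coordinates $t_a$ on the part of degree different from two. Let $R_X$ be the domain spanned by the homogeneous series
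$$\sum_\beta c_\beta(t)q^\beta,\qquad c_\beta\in\mathbf C[t],\qquad \deg q^\beta=c_1\cdot\beta,\quad\deg t_a=1-\tfrac12\deg a.$$
Here $\beta$ runs over the integral points of the closed cone of curves. Put $K_X=\operatorname{Frac}R_X$.

Each basis element $a$ gives a derivation $\partial_a$. In degree two it is given by $\partial_aq^\beta=(a\cdot\beta)q^\beta$, and otherwise it is $\partial/\partial t_a$. The quantum connection consists of the commuting operators
$$\partial_a+z^{-1}a\star,\qquad z\partial_z-z^{-1}E\star+\mu,$$
where $E$ is the Euler class and $\mu=(\deg-\dim X)/2$.

When $X$ is fibred over a curve $B$, **we retain only curve classes contracted to points of $B$**. We write $\varepsilon$ for cup product with the class of a fibre. Restriction to a general fibre $F$ respects quantum products and gives a map $R_F\to R_X$.

### 2.3. Blow-ups

Let $\varphi\colon\widetilde X\to X$ be the blow-up of $i\colon Z\hookrightarrow X$, of codimension $c$, with exceptional divisor $\mathsf E$. Let $\widehat R$ be the graded power series ring
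$$\mathbf C[\mathfrak q^{\pm1/(2c-2)}][[Q,\tilde\tau]],$$
where $Q$ is the Novikov variable of $X$ and $\tilde\tau\in A(\widetilde X)$.

**Theorem 2.1** ([Iri1, Theorem 5.18], [Iri2]). *There is a homogeneous invertible formal change of variables*
$$\tilde\tau\longmapsto(\tau,\varsigma_0,\dots,\varsigma_{c-2})\in A(X)\oplus A(Z)^{\oplus(c-1)}.$$
*Over $\widehat R[[z]]$, there is an isomorphism $\Psi$ from the quantum connection of $\widetilde X$ to the sum of those of $X$ and of $c-1$ copies of $Z$. Both maps are equivariant for Hodge groups. For $\widetilde X$, $X$ and $Z$ respectively, $q^\beta$ is replaced by*
$$Q^{\varphi_*\beta}\mathfrak q^{-\mathsf E\cdot\beta}e^{\tilde\tau\cdot\beta},\qquad Q^\beta e^{\tau\cdot\beta},\qquad Q^{i_*\beta}\mathfrak q^{-c_1(N_{Z/X})\cdot\beta/(c-1)}e^{\varsigma_j\cdot\beta}.$$

These substitutions embed $R_{\widetilde X}$, $R_X$ and $R_Z$ in $\widehat R$, since distinct exponentials are independent over polynomials. The unit coordinate of a summand translates its eigenvalues of $E\star$ and fixes the others. Hence **different summands have no eigenvalue in common**.

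**Lemma 2.2.**

1. *The change of variables is locally constant in smooth families of pairs $(X,Z)$.*
2. *Suppose that $X$ is fibred over $B$. Then $\Psi$ commutes with $\varepsilon$. If $Z$ dominates $B$ with connected fibres, the change of variables restricts to that of a general fibre. If $Z$ lies in a fibre, it restricts to the identity on a general fibre.*
3. *If $X$ is a blow-up of a K3 surface $S$ and $Z$ is a point, then $\tau$ and $\tilde\tau$ have the same component in $H^2(S)$.*

*Proof.* We use the reconstruction of [HYZZ] and [Iri1, §5.8], recalled in [Iri2]. The initial values $\tau^\circ,\varsigma_j^\circ,\Psi^\circ$ are universal expressions in $i^*$, $i_*$ and the Chern classes of $N_{Z/X}$. Let $\mathsf M$ be the sum of the normalised fundamental solutions of $X$ and $Z$. There is a Birkhoff factorisation
$$(\Psi^\circ)^{-1}\mathsf M=\mathsf M'\Psi^{-1},\qquad \mathsf M'=1+O(z^{-1}),$$
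and $\tilde\tau$ is the coefficient of $z^{-1}$ in $\mathsf M'(1)$. All inputs are deformation invariant, which proves (1).

Suppose that a linear map $\rho$ intertwines the inputs of two such factorisations. Then
$$(\mathsf M_2')^{-1}\rho\,\mathsf M_1'=\Psi_2^{-1}\rho\,\Psi_1.$$
The left side is $\rho+O(z^{-1})$ and the right side has no negative powers of $z$, so both equal $\rho$. Taking $\rho$ to be $\varepsilon$ or restriction to a fibre proves (2).

In (3), only exceptional curve classes contribute to Gromov–Witten invariants. By the divisor equation, translating $\tau$ by a class in $H^2(S)$ translates $\tilde\tau$ by the same class. Taking $\rho$ to be $-1$ on $H^2(S)$ and $1$ on its complement shows that there is no further shift. ∎

**Theorem 2.3** ([Gué, §2]). *Let $X$ be a rationally connected fourfold. If $Z$ is a surface, then $\Psi$ respects the classical decomposition $T(\widetilde X)=T(X)\oplus T(Z)(-1)$ and acts by a scalar on each summand. If $\dim Z<2$, it acts by a scalar on $T(\widetilde X)=T(X)$.*

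### 2.4. Verra fourfolds

Write $\Lambda_{K3}=U^{\oplus3}\oplus E_8(-1)^{\oplus2}$, with standard bases $e_i,f_i$ of the hyperbolic planes. Put
$$h=e_1+f_1,\qquad\Lambda=\{x\in h^\perp: x\cdot e_3\text{ is even}\}.$$
The K3 surface of a Verra fourfold with smooth discriminant can be marked so that its polarisation is $h$ and $\alpha$ has B-field $e_3/2$. The primitive cohomology of $V$ is then $\Lambda(-1)$. These fourfolds dominate an arithmetic quotient of $D(\Lambda)$; see [Las] and [vG, §9.8].

We have $H^*(V)=H_{\rm amb}\oplus H_{\rm prim}$. The ambient part has dimension 9 and is generated by the hyperplane classes $H_1,H_2$. The covering involution $\iota$ acts by $-1$ on $H_{\rm prim}$, which has dimension 21. Monodromy and $\iota$ generate a Zariski dense subgroup of $O(H_{\rm prim})$, so this group preserves Gromov–Witten invariants.

In small quantum cohomology, $c_1\star$ vanishes on $H_{\rm prim}$, because it commutes with $\iota$ and $V$ has index two. For general Novikov parameters, its generalised kernel on $H_{\rm amb}$ has dimension at most three ([BGMP], [Fay, §6]).

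## 3. The families and their K3 surfaces

### 3.1. Fourier–Mukai partners

Let $m=p_1\cdots p_r$ with distinct primes $p_i>3$, and put
$$\delta=e_2-m^2f_2,\qquad T=\delta^\perp\subset\Lambda.$$
Different values of $m$ give different divisors in the moduli space. Hence, for large $m$, a very general $\omega\in D(T)$ is the period of a Verra fourfold with smooth discriminant. We let $V(\omega)$ be any such fourfold.

For $u\in\{\pm1\}^r$, apply Nikulin's theorem to $\langle2m^2\rangle\oplus E_8(-1)^{\oplus2}$. This gives $g_u\in O^+(T)$ which fixes $\langle-2\rangle\oplus U(2)$, acts by $u_i$ on the $p_i$-part of $A_T$, and acts trivially on the 2-part. To ensure that $g_u\in O^+(T)$, compose if necessary with the reflection in a vector of square 2.

**Proposition 3.1.** *There is a Fourier–Mukai equivalence $\mathcal A_{V(\omega)}\simeq\mathcal A_{V(g_u\omega)}$.*

*Proof.* The complement of $T$ in the twisted Mukai lattice is
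$$N_0=U(2)\oplus\mathbf Zh\oplus\mathbf Z\delta.$$
Write $m=ab$, where $a$ is the product of the $p_i$ with $u_i=-1$. Choose $c$ with $cb\equiv1\pmod{a^2}$. Choose $y\in U(2)\oplus\mathbf Zh$ with $y^2=2(c^2b^2-1)/a^2$.

The vector $c\delta+a^2y$ has square $-2a^2$, and its reflection preserves $N_0$. This reflection acts by $-1$ on the $a$-part of $A_{N_0}$ and trivially on the rest. It therefore glues with $g_u$ to a Hodge isometry of twisted Mukai lattices.

Changing the sign of $h$ acts trivially on $A_{N_0}$, so we can make the isometry orientation preserving. Every such isometry is induced by a Fourier–Mukai equivalence [HS]. ∎

**Lemma 3.2.** *Let $V(\omega)=W_0,W_1,\dots,W_n$ be smooth projective fourfolds, each a blow-up or blow-down of the previous one. There are sublattices $T_i\subset T(W_i)$, corresponding under pullback, with $T_0=T(V(\omega))$. Each $T_i^{3,1}$ is an eigenline of $E\star$.*

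*Proof.* Let $\lambda$ be the eigenvalue on $H^{3,1}(W_0)$. Specialising to small quantum cohomology shows that its multiplicity on $H^{\rm ev}(W_0)$ is at most 24.

By Theorem 2.3, an eigenline pulls back to an eigenline. At a blow-down, it lies in one of the two summands, because they have no common eigenvalue. The multiplicity of $\lambda$ is preserved throughout. We must exclude the case $T_i\subset T(Z)(-1)$ for a surface centre $Z$.

In that case $p_g(Z)>0$, so the minimal model $Z_0$ has nef canonical class. For degree reasons, $E\star$ has a single eigenvalue on $H^{\rm ev}(Z_0)$. By Theorem 2.1, it corresponds to the eigenvalue on $H^{2,0}(Z)$. Thus $b_2(Z_0)\le22$.

The rank 20 lattice $T$ is therefore primitive in a unimodular lattice of rank at most 22. Then $A_T$ has at most two generators. However, its 2-part is $(\mathbf Z/2)^4$. ∎

### 3.2. A compact subfamily

**Lemma 3.3.** *Let $\mathcal U\subset D(T)$ be the preimage of a non-empty Zariski open subset of an arithmetic quotient. There are $k\ge1$ and a primitive sublattice $T'\subset T$ of signature $(2,2)$, orthogonal to $\eta=e_3-2^kf_3$, such that:*

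1. *$D(T')$ meets $\mathcal U$;*
2. *$T'$ is anisotropic, has odd discriminant, and has no vectors of square $-2$;*
3. *the orthogonal complement of $T'$ in $T$ is unimodular at every $p_i$;*
4. *the projection $\theta$ of $\xi=e_1+f_2$ to $T'_{\mathbf Q}$ is primitive in $T'^*$, and $-1<\theta^2<-1/4$.*

*Proof.* The divisors $\eta^\perp$ have distinct images as $k$ varies, so one of them meets $\mathcal U$. Put $v=e_1-f_1$ and $\delta'=e_2+m^2f_2$. The projection of $\xi$ to $T_{\mathbf Q}\cap\eta^\perp$ has square $-1/2+1/(2m^2)$. Choose a real four-dimensional subspace of $T_{\mathbf R}\cap\eta^\perp$ containing this projection and the positive plane of a point of $\mathcal U$. Condition (1) and the inequalities in (4) hold near this subspace.

We next prescribe local bases $y_1,\dots,y_4$. For every prime $\ell$, we have $E_8(-1)^{\oplus2}\otimes\mathbf Z_\ell\simeq U^{\oplus8}\otimes\mathbf Z_\ell$. Hence any even Gram matrix of rank four is realised by a primitive system $v+w_1,w_2,w_3,w_4$, with the $w_j$ in this summand.

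At 2, choose a unimodular Gram matrix. At 3, choose an anisotropic one divisible by 3. At $p_i$, take $\delta'$, $v$, and a basis of a unimodular plane in the $E_8$ summands. In each case, some basis vector pairs with $\xi$ to a unit.

Approximate these bases by integral vectors whose directions approximate a basis of the real subspace. After choosing $y_1$ with $y_1\cdot\xi\neq0$, impose further congruences on $y_2$ to make $\gcd_j(y_j\cdot\xi)=1$. The saturation of their span has all four properties. ∎

Set
$$P=T'^\perp\subset\Lambda_{K3},\qquad N=U\oplus P.$$
We view $N$ as the algebraic Mukai lattice of a K3 surface with transcendental lattice $T'$. It has signature $(2,18)$ and odd discriminant. By (3), the $m$-primary part of $A_N$ is generated by $\delta/m^2$. Define
$$\Gamma=\{\gamma\in O^+(N):\gamma(\delta/m^2)\equiv\pm\delta/m^2\bmod N\},\qquad \mathrm{Sh}=D(N)/\Gamma.$$
For a primitive $L\subset N$ of signature $(2,n)$, let $\mathrm{Sh}(L)$ be the quotient of $D(L)$ by its stabiliser in $\Gamma$. It is the normalisation of the image of $D(L)$ in $\mathrm{Sh}$.

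**Lemma 3.4.** *Suppose that $\eta$ is algebraic on $S$. Then an iterated blow-up of $V$ is isomorphic to the blow-up of a $\mathbf P^2$-bundle over a rational surface, with centre a blow-up $\widetilde S$ of $S$. The construction extends over small deformations on which $\eta$ remains algebraic.*

*Proof.* The lines in the fibres of $V\to\mathbf P^2$ form a $\mathbf P^1$-bundle over $S$ with Brauer class $\alpha$. Since $\eta\equiv e_3\pmod2$, this bundle is $\mathbf P(\mathcal G)$ for a vector bundle $\mathcal G$ with determinant $\eta$ or $\eta+h$.

Take a general section of $\mathcal G(nh)$ for $n\gg0$. Its zeros are simple, avoid the ramification curve, and have distinct images in $\mathbf P^2$. Let $\Sigma$ be the blow-up of these images, and put $\widetilde S=S\times_{\mathbf P^2}\Sigma$. We obtain a section of $\mathbf P(\mathcal G)$ over $\widetilde S$.

The smooth locus of $V_\Sigma\to\Sigma$ is the Weil restriction of this $\mathbf P^1$-bundle, so it also has a section. Projection from it identifies the blow-up of $V_\Sigma$ along the section with the blow-up of a $\mathbf P^2$-bundle along $\widetilde S$ [KS, §2]. Moreover, $V_\Sigma$ is the blow-up of $V$ along finitely many smooth fibres.

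Finally, $\mathcal G$ deforms whenever its projectivisation and determinant do. Sections of $\mathcal G(nh)$ then deform as well. ∎

## 4. The modular form of a K3 fibration

Let $\mathcal M$ be the quotient of $D(T')$ by a neat arithmetic group acting trivially on $A_{T'}$. It is a smooth projective surface.

For $r\in N^*$ with $-2<r^2<0$, let $\mathrm{NL}(r)$ be the divisor on $\mathcal M$ defined by
$$\sum_{\substack{t\in T'^*,\ r+t\in U\oplus\Lambda_{K3}\\ (r+t)^2=-2}}t^\perp.$$
If $r^2=-2$, let $\mathrm{NL}(r)$ be minus the Hodge class when $r\in N$, and zero otherwise. For a negative line $\ell\subset N_{\mathbf Q}$, put
$$\mathcal D_\ell=\sum_{r\in\ell\cap N^*,\ -2\le r^2<0}|r^2|\,\mathrm{NL}(r).$$
Only finitely many such divisors occur. Choose a general very ample curve in $\mathcal M$ on which numerically distinct $\mathcal D_\ell$ have distinct degrees. Let $B$ be a finite cover of it. We will replace $B$ by further covers when needed.

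There is a smooth projective K3 family $\mathcal S\to B$ with these periods. Indeed, choose a polarisation in $P$ on a very general fibre which is orthogonal to no $\beta\in P^*$ with $-2\le\beta^2<0$. Since $T'$ has no roots, this polarisation is orthogonal to no algebraic root at any point of $B$. The Torelli theorem and surjectivity of the period map give the family.

Let $\mathrm{GW}_\beta$, for $\beta\in P^*$, be the genus zero invariants of $\mathcal S$ in fibre classes. This section proves the following result.

**Theorem 4.1.** *The series*
$$Y=\sum_\beta(\beta^2)^{11}\,\mathrm{GW}_\beta\, q^\beta$$
*is a Fourier expansion of a meromorphic modular form of weight 20 on $D(N)$. This form depends only on $B\to\mathcal M$ and the identification $A_N\simeq A_{T'}$. If $\gamma\in O(N_{\mathbf C})$ identifies the germs of $Y$ at two points of $D(N)$, then $\gamma\in\Gamma$.*

*Proof.* This follows from Lemmas 4.2–4.4. ∎

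**Lemma 4.2.** *The first two assertions hold. Along $\ell^\perp$, the coefficient of the pole of order 20 is a fixed non-zero multiple of $B\cdot\mathcal D_\ell$, when $\ell^\perp$ is defined by a vector of square $-1$.*

*Proof.* The Noether–Lefschetz numbers of $B$ form a vector-valued modular form $\Phi$ of weight $\operatorname{rk}T'/2=2$ [KM]. Let $c(r)$ be the coefficient of $\Phi/\Delta$ with exponent $r^2/2$ in the component of $r\in N^*$. Here $\Delta$ is the discriminant modular form.

The Gromov–Witten/Noether–Lefschetz correspondence and the Yau–Zaslow formula [MP, KMPS] give
$$\mathrm{GW}_\beta=\sum_{n\mid\beta}n^{-3}c(\beta/n).$$
Consequently,
$$Y=\sum_{\beta>0}(\beta^2)^{11}c(\beta)\sum_{n\ge1}n^{19}q^{n\beta}.$$
Since $\Phi/\Delta$ has weight $-10$, its eleventh derivative is modular of weight 12, with zero constant terms. Up to a constant, the displayed series is the additive lift of this derivative, which has weight 20 [Bor, Theorem 14.3].

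By the same theorem, a vector $r$ with $r^2<0$ contributes a fixed multiple of $(r^2)^{11}c(r)/(r\cdot\Omega)^{20}$ to the singularity at $\Omega$. For $-2\le r^2<0$ we have $c(r)=B\cdot\mathrm{NL}(r)$, and $c(r)=0$ for $r^2<-2$. ∎

Put $a=-\theta^2$. For $y\in P$, there is a unique vector
$$r(y)=(1,\ \xi-\theta+y,\ n(y))\in N^*$$
of square $a-2$, and $n(y)$ is an integer-valued quadratic polynomial. These vectors are primitive and have the same class $\nu\in A_N$. Since $\xi\cdot\delta=1$, the $m$-part of $\nu$ generates the $m$-part of $A_N$.

All the lines $\mathbf Qr(y)$ have the same divisor
$$\mathcal D=2(2-a)\,\mathrm{NL}(r(0)).$$
It is effective and contains $\theta^\perp$. In particular, $Y$ has poles.

**Lemma 4.3.** *An isometry $\gamma$ as in Theorem 4.1 is real and preserves $D(N)$.*

*Proof.* We first show that $Y$ does not extend meromorphically across any boundary point of $D(N)$ in its quadric. Otherwise, by density, it extends near a point of a rational one-dimensional boundary component.

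Let $1+cA$ be the corresponding central unipotent subgroup. For $\Omega$ in a suitable open set, the function
$$c\longmapsto Y(\Omega+cA\Omega)=c^{-20}Y(A\Omega+c^{-1}\Omega)$$
is both periodic and meromorphic at infinity. It is therefore constant. By conjugation and Borel density, $Y$ is invariant under the identity component of $O(N_{\mathbf R})$. This contradicts the existence of poles.

Now let $\mathcal O$ be the component of $D(N)\cap\gamma^{-1}D(N)$ on which $\gamma^*Y=Y$. Suppose that $\mathcal O$ has a boundary point inside $\gamma^{-1}D(N)$. Since $D(N)$ is convex in its bounded realisation, $\gamma^*Y$ extends $Y$ across that point, which is impossible.

Thus $\gamma^{-1}D(N)\subset D(N)$, and equality follows by symmetry. A complex isometry preserving $D(N)$ is real. ∎

**Lemma 4.4.** *A real isometry $\gamma$ preserving $D(N)$ and $Y$ belongs to $\Gamma$.*

*Proof.* We claim that the components of $\mathcal D$ are disjoint. Let $t_1,t_2\in\theta+T'$ have square $-a$. The classes $\xi_j=\xi-\theta+t_j$ are isotropic and have degree one on $h$. Hence $v_j=2\xi_j-h$ satisfy
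$$v_j\cdot h=0,\qquad v_j^2=-2,\qquad v_1\cdot v_2\equiv2\pmod4.$$
If $t_1^\perp$ and $t_2^\perp$ meet, then $v_1,v_2$ lie in a negative definite space. This forces $v_1=\pm v_2$, and so $t_1=\pm t_2$.

The normal bundle of each component is dual to the Hodge bundle. Thus $\mathcal D$ has negative definite support, and no other effective divisor is numerically equivalent to it.

Let $\ell=\gamma(\mathbf Qr(y))_{\mathbf R}\cap N_{\mathbf Q}$. Comparing poles shows that $\ell$ is a line and that $B\cdot\mathcal D_\ell=B\cdot\mathcal D>0$. The line $\ell$ contains no root of $N$: roots are primitive in $N^*$ because $A_N$ has odd order, so a root line gives a negative degree. Hence $\mathcal D_\ell$ is effective. By our choice of $B$, we get $\mathcal D_\ell=\mathcal D$.

Compare multiplicities along $\theta^\perp$. Since $\theta$ is primitive and $a>1/4$, only $\pm\theta$ and $\pm2\theta$ can contribute. Their contributions are $2(2-a)$ and $2(2-4a)$, respectively. The first must occur, so $\ell$ contains a vector of square $a-2$ and class $\nu$. Therefore
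$$\gamma r(y)\in N^*,\qquad[\gamma r(y)]=s(y)\nu,\qquad s(y)=\pm1.$$

Third differences of $r(y)$ vanish, and $\nu$ has order greater than eight. Hence
$$s(-y)-3s(0)+3s(y)-s(2y)=0,$$
so $s$ is constant. Thus $\gamma$ maps all differences $r(y)-r(0)$ into $N$.

Second differences are $(0,0,y\cdot y')$, and the pairings on $P$ generate $\mathbf Z$ because $A_P$ has at most four generators. So the differences span $P\oplus\mathbf Z(0,0,1)$. Interchanging the two basis vectors of $U$ gives $\gamma N\subset N$. Finally, $\gamma\nu=\pm\nu$ implies $\gamma\in\Gamma$. ∎

## 5. Kähler points

### 5.1. The construction

Let $\mathcal X$ be a smooth projective threefold or fivefold fibred over $B$, with very general fibre $F$. We assume that monodromy acts trivially on $A(F)$. Fix an eigenline of $E\star$ in $H^{2,0}(F)$ or $H^{3,1}(F)$, respectively. View its eigenvalue $\lambda$ in $K=K_{\mathcal X}$, and put
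$$\mathsf D=z\partial_z-z^{-1}(E\star-\lambda)+\mu,\qquad\nabla_a=\partial_a+z^{-1}(a\star-\partial_a\lambda).$$
Let $\mathcal H$ be the generalised kernel of $\mathsf D$ on $z^{1/2}H^{\rm ev}(\mathcal X)\otimes K((z))$. By the formal decomposition of connections, it is finite-dimensional and its formation commutes with extension of $K$. It carries $\nabla$ and $\varepsilon$. We consider three conditions.

**(a)** The space $\mathcal H$ is free of rank 20 over $K[\varepsilon]/\varepsilon^2$, and $\mathsf D$ kills $\varepsilon\mathcal H$.

**(b)** Its elements have poles of order at most $3/2$, and their coefficients of $z^{-3/2}$ span a line.

These coefficients define $\Pi\in\mathcal H^\vee$ up to scale. Put $\mathcal N=(\varepsilon\mathcal H)^\vee$ and choose a splitting $\mathcal H^\vee=\mathcal N\oplus\varepsilon\mathcal N$. Write the Taylor expansion of $\Pi$ as
$$\exp\Big(\sum s_a\nabla_a\Big)\Pi=\Omega(s)+\varepsilon\Omega'(s).$$

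**(c)** The map $[\Omega(s)]$ is a formal submersion onto a smooth quadric $\mathcal Q\subset\mathbf P(\mathcal N)$. For the corresponding bilinear form, $\mathcal F=\frac12(\Omega,\Omega')$ descends to a formal section of $\mathcal O_{\mathcal Q}(2)$.

On a quadric of dimension 18, the eleventh power of the Laplacian is an invariant operator $\Box^{11}\colon\mathcal O(2)\to\mathcal O(-20)$ [GJMS]. Changing the splitting adds a quadratic form to $\mathcal F$, which this operator kills. Rescaling the bilinear form does not change $\Box^{11}\mathcal F$ up to isometry over $\overline K$. We call $\Box^{11}\mathcal F$ the *germ of $\mathcal X$*.

Fix a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index preserving $Y$. The variety $D(N)/\Gamma'$, its tautological flat bundle $\mathbb N$, its Hodge line and $Y$ are algebraic. Thus germs of $Y$ make sense at field-valued points.

**Definition 5.1.** We call $\mathcal X$ *modular* if (a)–(c) hold and, over an extension of $K$, its germ is isometric to the germ of $Y$ at a point $x$ of $D(N)/\Gamma'$. The image $\kappa$ of $x$ in $\mathrm{Sh}$ is its *Kähler point*.

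All these algebraic data, together with the countably many $\mathrm{Sh}(L)$ and their maps, are defined over a countable algebraically closed field $k_0\subset\mathbf C$. Every field we use embeds in $\mathbf C$ over $k_0$. Hence Theorem 4.1 applies to field-valued points.

**Lemma 5.2.** *The Kähler point is unique and belongs to $\mathrm{Sh}(K)$. The point $x$ and the identification $\mathbf P(\mathcal N)\simeq x^*\mathbf P(\mathbb N)$ are defined over a finite extension of $K$, and this identification is horizontal.*

*Proof.* The finite group $\Gamma/{\pm\Gamma'}$ acts freely on pairs consisting of a point and such an identification. By Theorem 4.1, all pairs matching the germs lie in one orbit. This gives uniqueness and finiteness, and Galois descent gives $\kappa\in\mathrm{Sh}(K)$.

The Taylor expansion of a matching pair matches the germ at $\Omega(s)$. So does the pair obtained by moving to $\Omega(s)$ in a flat frame. The two agree at $s=0$, so they agree by freeness of the action. This is horizontality. ∎

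### 5.2. Behaviour under blow-ups

**Theorem 5.3.**

1. *The threefold $\mathcal S$ is modular. Its Kähler point is the Fourier point, whose homogeneous coordinates are the $q$-expansions of holomorphic modular forms.*
2. *Let $\widetilde{\mathcal X}$ be a blow-up of $\mathcal X$ as in Lemma 2.2(2). Suppose that its chosen eigenline comes from $\mathcal X'$, where $\mathcal X'$ is either $\mathcal X$ or a horizontal threefold centre in a fivefold with rationally connected fibres. Then $\widetilde{\mathcal X}$ is modular if and only if $\mathcal X'$ is, and their Kähler points agree over $\operatorname{Frac}\widehat R$.*

*Proof.* (1) The even cohomology of $\mathcal S$ is free over $\mathbf C[\varepsilon]/\varepsilon^2$, with quotient $N_{\mathbf C}$. The class $c_1$ is a multiple of the fibre class, and $\lambda$ is the unit coordinate. The fundamental solution identifies $\mathcal H$ with $H^{\rm ev}(\mathcal S)\otimes K$, and $\mathsf D$ with $-c_1\cup$. This proves (a).

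By homogeneity, the most polar terms are multiples of $z^{-3/2}[\mathrm{pt}]$, and they do not involve the parameters of cohomological degree at least four. This proves (b). Up to universal signs, $\Pi$ is the small $J$-function at $z=1$, whose Taylor expansion is
$$e^s\Big(1+\sum_\beta \mathrm{GW}_\beta\, q^\beta e^{s\cdot\beta}(\beta-2[\mathrm{pt}])\Big),\qquad s\in H^2(\mathcal S).$$
Modulo $\varepsilon$, this is $\Omega=(1,s,s^2/2)$, which parametrises the Mukai quadric. The contribution of $\beta$ to $\Omega'$ is a multiple of $(0,\beta,s\cdot\beta-2)$, whose pairing with $\Omega$ is 2. Hence
$$\mathcal F=\sum_\beta \mathrm{GW}_\beta\, q^\beta e^{s\cdot\beta}+\text{a polynomial of degree at most four}.$$
Applying $\Box^{11}$ gives $Y$. We absorb the universal sign in the definition of $\mathcal F$.

(2) Theorems 2.1 and 2.3 show that the two eigenvalues agree on the fibres. By Lemma 2.2(2), they agree in $\widehat R$. This eigenvalue occurs in no other summand. Therefore $\Psi$ identifies the two spaces $\mathcal H$, together with $\nabla$, $\varepsilon$ and the orders of poles.

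The two Taylor expansions then differ by extension of scalars and composition with a formal submersion. Neither operation affects (a)–(c) or the germ. ∎

### 5.3. Restricting the parameters

Suppose that the very general fibres in a sequence of blow-ups deform over some base. Let $A^\circ(\mathcal X)\subset A(\mathcal X)$ consist of the classes whose restrictions to the fibre remain Hodge over that base. Apply Theorem 2.1 to a very general deformation, and then use Lemma 2.2(1) and (2). This shows that the changes of variables match the subspaces $A^\circ$.

If the fibres are rationally connected, $A^\circ$ contains all Hodge classes of degree at most two. It is then cut out by some of the polynomial variables $t$. Let $R^\circ$ be the quotient of $R_{\mathcal X}$ by these variables.

Given a projective point with coordinates in $R_{\mathcal X}$, take its terms of lowest order in these variables. If they are proportional to a vector over $R^\circ$, we call that vector the *restriction* of the point to $A^\circ$. The same definition applies to $\widehat R$.

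The changes of variables preserve the order of vanishing along $A^\circ$. Thus the existence and the value of a restriction are preserved by blow-ups and blow-downs. So is the property of being *submersive*, meaning that the derivations along $A^\circ$ span the tangent space of the target.

## 6. The Kähler point of a Verra family

Let $\mathcal V\to B$ be a smooth projective model of the Verra family associated with $\mathcal S$. Choose it so that $\iota$ extends. For $I\subset\{\delta,\eta\}$, let $A_I$ be the subspace $A^\circ$ for deformations on which the classes in $I$ remain algebraic. On a very general fibre, it is $H_{\rm amb}\oplus\operatorname{span}(I)$.

**Theorem 6.1.** *The fivefold $\mathcal V$ is modular. There is a sublattice $M\subset N\cap\delta^\perp$, of signature $(2,1)$ and determinant $-2$ or $-8$, with the following property. Let $N_\delta$ be the saturation of $M\oplus\mathbf Z\delta$. Then $\kappa$ restricts on $A_\delta$ to a submersive point of $\mathrm{Sh}(N_\delta)$. Its further restriction to $A_\varnothing$ lies on the curve $\delta^\perp$.*

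We need two lemmas. Let $N_3$ and $N_2$ be the saturations of $U\oplus\langle h,\delta,\eta\rangle$ and $U\oplus\langle h,\eta\rangle$.

**Lemma 6.2.** *The fivefold $\mathcal V$ is modular. Its Kähler point restricts on $A_{\delta,\eta}$ to a submersive point of $\mathrm{Sh}(N_3)$. This restricts on $A_\eta$ to a submersive point of the image of $D(N_2)$ in $\mathrm{Sh}(N_3)$.*

*Proof.* Perform Lemma 3.4 over the generic point of $B$. Weak factorisation [AKMW] connects any two smooth projective models of the same generic fibre by blow-ups and blow-downs with vertical centres. We obtain a sequence from $\mathcal S$ to a model of $\widetilde S$, then to a fivefold blown up along that model, and finally to $\mathcal V$. Theorem 5.3 proves modularity.

By Lemma 2.2(2) and (3), the monomials $q^\beta$, for $\beta\in P^*$, are unchanged along the threefold steps. So the Kähler point of the threefold centre is still the Fourier point.

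Consider its image in $\widehat R$ at the step where this centre is blown up. The normal class and all divisors of the ambient fourfold restrict into $A_\eta$. Therefore, on $A_{\delta,\eta}$, the image of $q^\beta$ depends only on the pairings of $\beta$ with $h,\delta,\eta$. Distinct pairings give independent exponentials.

The restriction of a Fourier series is thus the Fourier series of its restriction to $D(N_3)$. The same holds on passing to $A_\eta$ and $D(N_2)$. Section 5.3 carries these assertions to $\mathcal V$. ∎

We next expand around small quantum cohomology. Choose an $\iota$-invariant ample class $\mathsf h$ on $\mathcal V$, and invariant extensions of multiples of $H_1,H_2$. Let $\mathbb K$ be the algebraic closure of $\mathbf C(y_1,y_2)((y))$. There is an embedding
$$R_{\mathcal V}\hookrightarrow\mathcal O=\mathbb K[[s]],\qquad t_a\mapsto s_a,\qquad q^\beta\mapsto y_1^{H_1\cdot\beta}y_2^{H_2\cdot\beta}y^{\mathsf h\cdot\beta}e^{s\cdot\beta}.$$
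It respects the derivations, and $\iota$ acts $\mathbb K$-linearly on $\mathcal O$. We identify $\mathbb K$ with $\mathbf C$ over $k_0$.

Let $A_{\rm prim}$ be the 17-dimensional space of primitive Hodge classes on a very general fibre $V$.

**Lemma 6.3.** *The Kähler point lifts to a formal map $\Omega\colon\operatorname{Spf}\mathcal O\to D(N)$ which factors through the parameters of $V$. There is an orthogonal decomposition*
$$N_{\mathbf C}\simeq M_{\mathbf C}\oplus A_{\rm prim},\qquad\dim M_{\mathbf C}=3,$$
*for which $\Omega$ is $O(A_{\rm prim})$-equivariant, with trivial action on $M_{\mathbf C}$.*

*Proof.* The Gysin map, multiplied by $z^{-1/2}$, identifies $\varepsilon\mathcal H$ with a 20-dimensional space of solutions of $\mathsf D$ in $A(V)\otimes K((z))$. They have at most simple poles, and their polar coefficients define $\Omega$.

At $s=0$, the eigenvalue $\lambda$ is zero and has multiplicity at most $3+17$ on $A(V)$. Its summand therefore extends to a free $\mathcal O[[z]]$-module $\mathcal E$ of rank 20. The solutions span it generically after inverting $z$.

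*The solutions extend over $\mathcal O$.* Generic regularity implies that $\mathcal E'=\sum_n\mathsf D^n\mathcal E$ lies in $z^{-c}\mathcal E$ for some $c$. Hence it is finitely generated. By Nakayama's lemma, $\mathsf D$ is invertible on $z^n\mathcal E'$ for large $n$.

Its kernel can therefore be computed on the finite $\mathcal O$-module $z^{-1}\mathcal E'/z^n\mathcal E'$, where taking kernels commutes with localisation. The kernel is a coherent module of rank 20 with a flat connection, so it has a flat basis. This basis stays independent at $s=0$, since a flat section vanishing there is zero.

*The map $\Omega$ is defined at $s=0$.* Otherwise, no solution at $s=0$ has a pole. The Poincaré pairing is constant and non-degenerate on these solutions, so they form a basis of $\mathcal E|_{s=0}$. The operators $y_i\partial_{y_i}+z^{-1}H_i\star$ preserve the space of solutions. Hence both $H_i\star$ vanish on $\mathcal E|_{s=z=0}$. This is impossible, because the ambient part of that space is a three-dimensional factor of an algebra generated by $H_1,H_2$.

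In a flat frame, we obtain a formal map $\Omega$ to the quadric. The symmetry from Section 2.4 gives the decomposition and the equivariance.

*The map $\Omega$ lifts $\kappa$.* Choose a formal arc through $s=0$ along which the data of Lemma 5.2 are generically defined and unramified. After a finite cover of the arc, $x^*\mathbf P(\mathbb N)$ has trivial connection.

An arc approaching the boundary of a toroidal compactification of $D(N)/\Gamma'$ has non-zero nilpotent residue. Our arc is therefore centred in the interior, and it lifts to $D(N)$. In flat frames, the identification of Lemma 5.2 is constant. It identifies $\Omega$ with a lift of $\kappa$ on the formal neighbourhood of the generic point of the arc. Since $\mathcal O$ embeds in the ring of this neighbourhood, the identity holds over $\mathcal O$. ∎

*Proof of Theorem 6.1.* By equivariance, $\Omega(0)$ lies in $\mathbf P(M_{\mathbf C})$, and $\Omega$ maps $A_I$ into $\mathbf P(M_{\mathbf C}\oplus\operatorname{span}(I))$. Write $\boldsymbol\delta,\boldsymbol\eta$ for the images in $N_{\mathbf C}$ of $\delta,\eta\in A_{\rm prim}$.

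By Lemma 6.2, we can translate $\Omega$ by $\Gamma$, and then by the stabiliser of $N_3$, so that
$$(N_3)_{\mathbf C}=M_{\mathbf C}\oplus\mathbf C\boldsymbol\delta\oplus\mathbf C\boldsymbol\eta,\qquad(N_2)_{\mathbf C}=M_{\mathbf C}\oplus\mathbf C\boldsymbol\eta.$$
Taking orthogonal complements gives $\mathbf C\boldsymbol\delta=\mathbf C\delta$.

The Kähler point is intrinsic, so $\iota$ fixes it. Since $\Omega$ is generically submersive, the involution $(1,-1)$ of $M_{\mathbf C}\oplus A_{\rm prim}$ belongs to $\Gamma$. Let $M$ be its fixed lattice. It has signature $(2,1)$ because it contains $\Omega(0)$ after complexification.

At an odd prime, $M$ is an orthogonal summand of $N_2$, and is therefore unimodular. At 2, it is the fixed lattice of an involution of an even unimodular lattice, and is therefore 2-elementary. Its rank is three, so its determinant is $-2$ or $-8$.

It remains to check submersivity on $A_\delta$. Equivariance gives
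$$\Omega=\Omega_M+\phi\,t_{\rm prim},$$
where $\Omega_M$ and $\phi$ depend only on the ambient parameters and on $t_{\rm prim}^2$. The direction of $t_{\rm prim}$ accounts for 16 of the 18 dimensions of the quadric. The remaining two are already swept out when $t_{\rm prim}\in\mathbf C\delta$.

Finally, on $A_\varnothing$ the map lands in $D(M)=\delta^\perp$. ∎

## 7. Chains of rational curves

### 7.1. Initial terms

Consider a sequence of fivefolds over $B$ with rationally connected fibres, related by blow-ups and equipped with compatible subspaces $A^\circ$. Suppose that their rings $R^\circ$ carry compatible points of a projective variety $\mathcal Z$.

A *weight* $w$ on one of these fivefolds consists of a rational ample class and non-negative rational weights for the variables $t$. The terms of lowest weight in a vector of homogeneous coordinates are polynomials in $t$ and the $q^\beta$. They define a rational map from a torus to $\mathcal Z$. Let $C_w$ be the closure of its image, which is unirational.

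**Proposition 7.1.** *Any two of the subvarieties $C_w$ are joined by a finite sequence of them in which consecutive members are nested.*

*Proof.* On a fixed fivefold, join two weights by a segment. Only finitely many monomials are minimal somewhere on the segment. The initial vector thus changes at finitely many rational points. Near such a point $w$, the initial vectors are initial terms of the one at $w$. They satisfy the equations of $C_w$.

For a blow-up, choose an ample class $\mathsf h$ downstairs and give all $t$ weight zero. Filter $\widehat R^\circ$ by the $\mathsf h$-degree of $Q$. The change of variables is invertible modulo $Q$, so the resulting initial vector defines $C_{\mathsf h}$.

Upstairs, this is the vector of terms of lowest $\varphi^*\mathsf h$-degree. For small rational $c>0$, its initial terms with respect to $-\mathsf E$ form the initial vector for the ample class $\varphi^*\mathsf h-c\mathsf E$. Therefore $C_{\varphi^*\mathsf h-c\mathsf E}\subset C_{\mathsf h}$. ∎

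### 7.2. The modular surface

Let $L$ be an even lattice of signature $(2,2)$ and determinant $1$, $4$ or $16$. Fix $x_1\in L$ with $x_1^2=-2$. Let $\mathcal Z_m$ be the Baily–Borel compactification of $D(L)/\Gamma_m$, where
$$\Gamma_m=\{\gamma\in O^+(L):\gamma x_1\equiv\pm x_1\bmod mL\}.$$
We identify $u\in\{\pm1\}^r$ with the corresponding residue modulo $m$.

**Theorem 7.2.** *There is an integer $d_0$, independent of $(L,x_1)$, such that the following holds when all $p_i\equiv-1\pmod{d_0}$. The surface $\mathcal Z_m$ has finitely many rational curves. Suppose that $x_2\in L$ satisfies*
$$x_2^2=-2,\qquad x_2\equiv ux_1\bmod mL,\qquad u\ne\pm1.$$
*Then the closures of $x_1^\perp$ and $x_2^\perp$ are disjoint, and no chain of rational curves joins them.*

We use two results. First, the gonality of a congruence modular curve is bounded below by a positive constant times its index [Abr]. Second, two non-isotrivial elliptic curves over a complex function field are isogenous if their $p$-torsion local systems are isomorphic and $p$ is large in terms of the gonality [BT, Theorem 1].

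*Proof.* There are finitely many pairs $(L,x_1)$ up to isometry, so we fix one. The space $L_{\mathbf Q}$ is split at infinity and at all odd primes, hence over $\mathbf Q$. Identify it with the $2\times2$ matrices, with $x^2=-2\det x$ and $x_1=1$. Then $D(L)=\mathbf H\times\mathbf H$, and for $x^2<0$ the curve $x^\perp$ is the graph of $x$.

Choose $n\ge3$ such that $L[1/n]=\operatorname{Mat}_2(\mathbf Z[1/n])$ and $\Gamma(n)^2$ preserves $L$. For $m$ coprime to $n$, there is a finite map
$$\big(X(nm)\times X(nm)\big)/\mathrm{SL}_2(\mathbf Z/m)\longrightarrow\mathcal Z_m$$
of degree bounded independently of $m$.

Let $C\subset\mathcal Z_m$ be a rational curve. Let $\widetilde C\subset X(nm)^2$ be a component of its preimage, with stabiliser $G\subset\mathrm{SL}_2(\mathbf Z/m)$. Then $\widetilde C/G$ has bounded gonality. One projection is non-constant, so $X(nm)/G$ has bounded gonality too. Thus $G$ has bounded index. If the $p_i$ are large, $G$ is the whole group. Since this group has no fixed point on $X(nm)$, both projections are non-constant.

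The two elliptic curves over $\widetilde C/G$ have isomorphic $m$-torsion, so they are isogenous by [BT]. Hence $C$ is the image of $x^\perp$ for a primitive integral matrix $x$. The curve $\widetilde C/G$ dominates $X_0(\det x)$, so $\det x$ is bounded. Moreover, $x$ commutes with $G$ up to sign modulo $m$. Since $G$ is perfect, $x$ is scalar modulo $m$.

After clearing bounded denominators, we obtain a constant $d\ge2$ such that every rational curve is defined by a vector $x\in L$ with
$$0<-x^2\le d,\qquad x\equiv k(x)x_1\bmod mL.\tag{7.1}$$
This proves finiteness. The vectors $x_1,x_2$ also satisfy (7.1). If the $p_i$ exceed $d$, then $k(x)$ is a unit, because $x^2\equiv-2k(x)^2$.

Take $d_0$ large and divisible by $8(d^2)!$. For $0<|c|\le d^2$, the Legendre symbol $(c/p_i)$ is then independent of $i$. Define
$$\chi(x)=\Big(\Big(\frac{k(x)}{p_i}\Big)\Big)_i\in\{\pm1\}^r/\{\pm1\}.$$
This is invariant under $\Gamma_m$.

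Suppose that the curves of two vectors $x,x'$ satisfying (7.1) meet. After translation, both vectors are orthogonal to a positive plane or to a primitive isotropic vector $e$. In the first case, $|x\cdot x'|\le d$ by Cauchy–Schwarz.

In the second case, the split binary lattice $e^\perp/e$ embeds in $U$. A vector of $U$ with non-zero square of size at most $d$ has coordinates of size at most $d/2$. Thus $|x\cdot x'|\le d^2$ in both cases.

Since $x\cdot x'\equiv-2k(x)k(x')$, this integer is non-zero, and $\chi(x)=\chi(x')$. Hence $\chi$ is constant along chains. Finally, $p_i\equiv3\pmod4$ gives $\chi(x_1)=1$ and $\chi(x_2)=u$. ∎

## 8. Failure of the birational categorical Torelli theorem

Enlarge $d_0$ so that the fourfolds of Section 3.1 exist.

**Theorem 8.1.** *Suppose that all $p_i\equiv-1\pmod{d_0}$, and let $\omega\in D(T)$ be very general. The fourfolds $V(g_u\omega)$ have Fourier–Mukai equivalent Kuznetsov components. If $V(g_u\omega)$ and $V(g_v\omega)$ are birational, then $u=\pm v$.*

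*Proof.* The first assertion is Proposition 3.1. For the second, put $g=g_vg_u^{-1}$ and rename $uv$ as $u$. We must compare $V(\omega)$ with $V(g\omega)$, where $u\neq\pm1$.

Suppose that the periods for which they are birational do not lie in a countable union of proper analytic subsets. By countability of the components of Hilbert schemes, a birational map exists over a variety $\mathcal B$ that is generically finite and dominant over an arithmetic quotient of $D(T)$. After shrinking and taking a finite cover, we have a weak factorisation in smooth families over $\mathcal B$. Lemma 3.2 and Theorem 2.3 show that, on every fibre, the distinguished eigenline passes from one end to the other without entering a centre.

Choose $\eta$ and $T'$ by Lemma 3.3, so that $D(T')$ meets the open image of $\mathcal B$. Choose $B$ as in Section 4, mapping rationally to $\mathcal B$. Pass to a cover over which the constructions of Lemma 3.4 exist at both ends and monodromy is trivial on all Hodge classes involved. Restrict the factorisation to $B$ and insert vertical blow-ups and blow-downs. This gives a sequence of smooth projective fivefolds from $\mathcal V$ to $\mathcal V'$.

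The second family has transcendental lattice $gT'$. This is again orthogonal to $\eta$, because $g$ fixes $\eta$. By Nikulin's theorem, we can identify its algebraic Mukai lattice with $N$, compatibly with the gluings to $T'$ and with the chosen period domains. Under this identification, its class $\delta$ becomes a vector $\delta_2$ with
$$\delta_2^2=-2m^2,\qquad[\delta_2/m^2]=u[\delta/m^2]\in A_N.\tag{8.1}$$
By Theorem 4.1, the two families define the same modular form $Y$.

Theorems 5.3 and 6.1 show that every fivefold in the sequence is modular, with compatible Kähler points. Restrict these points to the classes that remain Hodge over $\mathcal B$. Applying Theorem 6.1 at the first end gives compatible dominant points of a surface $\mathrm{Sh}(N_\delta)$.

Applying it at the second end must give the same surface. After translating by $\Gamma$ and changing sign if necessary, we therefore have $\delta_2\in N_\delta$, and (8.1) still holds. Setting the remaining primitive parameter to zero at the two ends gives points on $\delta^\perp$ and $\delta_2^\perp$, respectively.

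Put
$$x_1=\delta/m,\qquad x_2=\delta_2/m,\qquad L=N_\delta+\mathbf Zx_1.$$
The lattice $L$ is an even overlattice of $M\oplus\langle-2\rangle$, so its determinant is $1$, $4$ or $16$. The stabiliser of $N_\delta$ in $\Gamma$ maps into $\Gamma_m$. Equation (8.1) gives $x_2\equiv ux_1\bmod mL$. We may thus regard the restricted Kähler points as points of $\mathcal Z_m$.

At either end, choose a weight that is very large on the remaining primitive parameter. The corresponding $C_w$ lies in the closure of $x_1^\perp$ or $x_2^\perp$, respectively. Proposition 7.1 joins these two sets by a chain of unirational subvarieties. Since $\mathcal Z_m$ has only finitely many rational curves, each member is a point or a rational curve. This contradicts Theorem 7.2. ∎

**Corollary 8.2.** *For every $n$, there exist $n$ pairwise non-birational Verra fourfolds with Fourier–Mukai equivalent Kuznetsov components.*

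*Proof.* Choose $r$ with $2^{r-1}\ge n$. Dirichlet's theorem supplies $r$ primes congruent to $-1$ modulo $d_0$. Apply Theorem 8.1. ∎

### 8.1. Open problems

Lemma 3.2 uses that every centre has dimension at most two. The proof therefore does not survive multiplication by projective spaces.

**Question 8.3.** Are the fourfolds of Theorem 8.1 stably birational?

We also leave open the question of [JM] whether $\mathbf L$-equivalent Verra fourfolds have equivalent Kuznetsov components.
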